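\documentclass[12pt]{article}
\title{Local-Global Principles in Fields of Finite Burden}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\bdn}{\operatorname{bdn}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Kk}{\mathbb{K}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

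\begin{document}
\maketitle

\begin{abstract}
We study arbitrary infinite fields of finite burden. Such a field has
only finitely many places whose localization is not algebraically
closed. These places are definable, and their number is at most the
burden. A finite extension is determined, up to finitely many
possibilities, by its degree and its localizations. In degrees at
least two, Galois cohomology is the direct sum of the local cohomology
groups. In particular, the Hasse principle holds for central simple
algebras, norm equations, and quadrics of positive dimension.
\end{abstract}

\section{Introduction}
Johnson \cite{J-fork} showed that an existentially closed field with
$n$ orderings, valuations, and $p$-valuations has burden $n$. Many
more fields of finite burden were found by Montenegro \cite{Mon} and
by Montenegro and Rideau-Kikuchi \cite{MR}. In all these examples one
starts with finitely many places and a local-global principle, and
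deduces finite burden. We will go in the other direction, assuming
nothing but finite burden.

To state the result we need some terminology.
\begin{itemize}
\item A \emph{place} of a field $K$ is a V-topology, that is, the
  topology of a non-trivial valuation or absolute value. Every
  ordering gives a place.
\item The \emph{localization} $K_\sigma$ at a place $\sigma$ is the
  relative algebraic closure of $K$ in its $\sigma$-completion.
\item $\Sigma(K)$ is the set of all places $\sigma$, definable or not,
  for which $K_\sigma$ is not algebraically closed.
\end{itemize}

\begin{theorem}\label{main}
Let $K$ be an infinite field, possibly with extra structure, of finite
burden $d$. Let $\Sigma=\Sigma(K)$.
\begin{enumerate}
\item\label{m1} $\Sigma$ has at most $d$ elements, and each is a
  definable topology.
\item\label{m2} (Krasner's lemma.) Let $f\in K[t]$ be monic and
  separable, and let $\sigma$ be a place. Then $K_\sigma[t]/(g)\cong
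  K_\sigma[t]/(f)$ for all monic $g\in K[t]$ of the same degree which
  are sufficiently $\sigma$-close to $f$.
\item\label{m3} (Hermite finiteness.) For each \'etale $K$-algebra
  $L$, there are only finitely many \'etale $K$-algebras $L'$ of the
  same dimension, up to isomorphism, such that $L'\otimes
  K_\sigma\cong L\otimes K_\sigma$ for all $\sigma\in\Sigma$.
\item\label{m4} (Hasse principle.) For every discrete torsion Galois
  module $A$ and every $q\ge2$, restriction is an isomorphism
  \[ H^q(K,A)\ \cong\ \bigoplus_{\sigma\in\Sigma}H^q(K_\sigma,A).\]
\end{enumerate}
\end{theorem}

We do not assume that $K$ is large or bounded, or that it comes with a
topology. Corollary~\ref{consequences} derives analogues of the
Albert--Brauer--Hasse--Noether theorem, the Hasse norm theorem, and
the Hasse--Minkowski theorem.

The bound in (\ref{m1}) is attained by existentially closed fields
with $d$ orderings. Pseudofinite fields, where $\Sigma$ is empty, show
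that the finite ambiguity in (\ref{m3}) and the restriction $q\ge2$ in
(\ref{m4}) are needed. Granting the geometric Lang conjecture, finite
burden cannot be weakened to NTP$_2$: the stable field of
\cite{stable} has infinitely many quadratic extensions and no
definable place.

\subsection{Related and future work}
Two special cases were understood. Fields of finite burden with NIP
are the dp-finite fields, classified by Johnson \cite{J-I,J-V,J-VI}.
Supersimple fields are bounded, by Pillay and Poizat \cite{PP}, and
have trivial Brauer group, by Pillay, Scanlon, and Wagner \cite{PSW}.
There are related results for large fields in \cite{PW,KMW}. For
general fields of finite burden, Chernikov, Kaplan, and Simon
\cite{CKS} proved perfection and the finiteness of $K^\times/K^{\times
p}$ for almost all primes $p$. The finiteness of $\Sigma$ appears in
\cite{MR} as a hypothesis, called (F$_1$). In \cite[\S5]{J-VI},
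Johnson asks whether the analysis of dp-finite fields can be extended
to finite burden.

Several of our tools are adapted from that analysis. The sets $N(Y)$
of \S\ref{sec-wide} come from \cite{J-I}. Lemma~\ref{guard} is
modeled on the guarding sets of \cite{J-V}, and the passage from
Lemma~\ref{breadth} to valuations also follows \cite{J-V}.
Theorem~\ref{hull} is related to the decomposition of topologies in
\cite{J-VI}. Without NIP, a set of full burden can have empty
interior, and Sections~\ref{sec-wide} and \ref{sec-local} supply
replacements for the arguments that use NIP. The sets $S_f$ of
\S\ref{sec-ext} are those of \cite{PP}. The use of $x^p-ay^p$ in
\S\ref{sec-hasse} is in the spirit of \cite{PSW}, and the use of
affine-invariant means is in the spirit of Bergelson and Moreira
\cite{BM}.

We also need the sub-additivity of burden, in a form that keeps track
of formulas. Sub-additivity in NTP$_2$ theories was conjectured by
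Chernikov \cite{Ch}. It was proved under NIP by Kaplan, Onshuus, and
Usvyatsov \cite{KOU}, and under dependent dividing by Takahashi
\cite{Tak}. We prove the required statement in \S\ref{sec-burden},
borrowing from \cite{KOU} the idea of storing copies of rows in the
base.

Theorem~\ref{main} stops short of a classification. That would call
for a Hasse principle for all smooth geometrically integral varieties,
which includes the finite rank case of the open conjecture that
infinite supersimple fields are PAC. We do not prove this.

\subsection{Conventions}
Throughout, $K$ is as in Theorem~\ref{main}, viewed as a one-sorted
structure, and $\Kk\succeq K$ is a monster model. Definable and
type-definable sets may use a small set of parameters. We write
$V^{(m)}$ for the $m$-fold sumset $V+\cdots+V$. A \emph{dilate} of $V$
is a set $\lambda V$ with $\lambda\ne0$. We write $V\lesssim_C U$ if
$C$ translates of $U$ cover $V$, and $V\lesssim U$ if this holds for
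some finite $C$.

We use the following standard facts about places of a perfect field;
see \cite{PZ}, \cite{EP}, and \cite[VI.8]{Bou}.
\begin{description}
\item[(V1)] Finitely many distinct places are independent: non-empty
  open sets, one for each place, always have a common point.
\item[(V2)] A non-constant $g\in K[t]$ has a root in $K_\sigma$ if and
  only if $0$ is in the $\sigma$-closure of $g(K)$.
\item[(V3)] If $L/K$ is finite, then $L\otimes K_\sigma\cong\prod_\rho
  L_\rho$, where $\rho$ runs over the places of $L$ above $\sigma$.
\end{description}

\subsection{Outline}
Section~\ref{sec-burden} shows that burden behaves like a dimension.
In Section~\ref{sec-wide} we show that sets of full burden give rise
to approximate subgroups, and in Section~\ref{sec-top} we turn these
into a definable ring topology. Section~\ref{sec-places} extracts the
places and proves part (\ref{m1}). Section~\ref{sec-local} proves a
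finiteness theorem for disjoint families of definable sets, which
yields parts (\ref{m2}) and (\ref{m3}) in Section~\ref{sec-ext}. Part
(\ref{m4}) is proved in Section~\ref{sec-hasse}.

\section{Some facts about burden}\label{sec-burden}
A \emph{pattern} of depth $r$ in a type-definable set $X$ is an array
of formulas $\phi_i(x;c_{i,t})$, for $1\le i\le r$ and $t<\omega$,
such that the rows are $k$-inconsistent for some $k$ and each path is
consistent with $X$. Realizations of the paths are called
\emph{witnesses}. If $t$ takes only $w$ values, we speak of a pattern
of \emph{width} $w$. The burden $\bdn X$ is the greatest depth of a
pattern of infinite width in $X$. A partial type $\pi(x;u_0)$ is
\emph{consistent along} a sequence $(u_t)$ if $\bigcup_t\pi(x;u_t)$ is
consistent.

\begin{fact}[\cite{Adler,Ch}]\label{basics}~
\begin{description}
\item[(a)] If $X$ is defined over $A$, the rows of a pattern can be
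  made mutually $A$-indiscernible without changing the $\phi_i$ or
  $k$. The pattern then lies in a complete type over $A$ contained in
  $X$.
\item[(b)] Patterns in $X$ and $Y$ combine to a pattern in $X\times
  Y$. A pattern can be pushed forward along a definable map with
  fibers of size at most $e$, replacing $k$ with $ek$.
\item[(c)] Suppose $\bdn(a/A)\le m$. Among $m+1$ mutually
  $A$-indiscernible sequences there is one, say $(u_t)$, along which
  $\tp(a/Au_0)$ is consistent.
\item[(d)] A theory whose home sort has finite burden is NTP$_2$.
\end{description}
\end{fact}

In the next three lemmas, $I=(I_1,\ldots,I_r)$ is a mutually
$A$-indiscernible array with rows $I_i=(c_{i,t})_{t<\omega}$. Write
$c_i=c_{i,0}$, $c=(c_1,\ldots,c_r)$, and $c_J=(c_j)_{j\in J}$. The
\emph{diagonal} is the sequence
$(c_{1,t},\ldots,c_{r,t})_{t<\omega}$. The first lemma is a form of
the array-dividing lemma of Ben Yaacov and Chernikov \cite{BYC}.

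\begin{lemma}\label{array}
If an $A$-formula $\psi(y;c)$ is consistent along the diagonal, then
its instances at all the paths through $I$ are jointly consistent.
\end{lemma}
\begin{proof}
Let $(b_t)_{t<\omega}$ and $(e_{t,j})_{t,j<\omega}$ be mutually
indiscernible, the second ordered lexicographically. Suppose
$\{\chi(y;b_t,e_{t,0}):t<\omega\}$ is consistent. It is enough to show
that $\{\chi(y;b_t,e_{t,j}):t<\omega,\ j<w\}$ is consistent for each
$w$, since we can apply this to the rows of $I$ one after another.

We show by induction on $n$ that one can allow all $j<w$ for $t<n$,
keeping $j=0$ for $t\ge n$. Suppose this holds for $n$ and fails for
$n+1$, the failure involving only $t\le n+l$. Let $\theta(y)$ be the
conjunction of the formulas with $t<n$. For $t=n+h(l+1)$, $h<\omega$,
consider the row
\[ \theta(y)\wedge\chi(y;b_t,e_{t,j})\wedge
   \bigwedge_{t<t'\le t+l}\chi(y;b_{t'},e_{t',0})\qquad(j<\omega).\]
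These rows are $w$-inconsistent, and the paths are consistent by
induction. This contradicts NTP$_2$.
\end{proof}

\begin{lemma}\label{store}
Suppose $\bdn(a/A)\le m$ and $J\subseteq\{1,\ldots,r\}$ satisfies
$r-|J|>m$. Then there are $i\notin J$, a sequence $F\equiv_A I_i$ all
of whose terms realize $\tp(c_i/Aac_J)$, and an array $I'\equiv_{Ac}I$
which is mutually indiscernible over $AF$.
\end{lemma}
\begin{proof}
Let $e=ac_J$. For $i\notin J$, let $\Gamma_i(Y;e)$ be the partial type
expressing the two conditions on $F$. If $F\models\Gamma_i$ and
$\tp(F/Ac)$ is consistent along the diagonal, then Lemma~\ref{array},
Ramsey's theorem, and an automorphism produce $I'$. So suppose this
never happens. The formulas inconsistent along the diagonal are closed
under disjunction. Hence each $\Gamma_i(Y;e)$ implies a formula
$\psi_i(Y;c)$ which is inconsistent along the diagonal.

By a \emph{copy} of $I$ we mean an array with infinite rows whose
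finite increasing subarrays have the same types over $A$ as those of
$I$. Let $R$ be a copy in which each row $R_l$ is an infinite sequence
of \emph{blocks}, each block being of the form $u=(u^0,u^1,\ldots)$.
For $i\notin J$ and $X=(e^0,\ldots,e^{n-1})$, let $P_i(X;u,R)$ say
that there are tuples $c^0,\ldots,c^{n-1}$ such that
\begin{itemize}
\item $e^jc^j\equiv_A ec$ and $c^j_i=u^j$ for all $j<n$;
\item the array whose $i$th row is $u$, and whose $l$th row for $l\ne
  i$ is $c^0_l,\ldots,c^{n-1}_l$ followed by $R_l$, is a copy of $I$.
\end{itemize}
This condition is type-definable over $A$, and it persists when the
$R_l$ are thinned out. Say that $n$ is \emph{attained at $i$} if some
$X$ of length $n$ satisfies $P_i(X;u,R)$ for every block $u$ of $R_i$.
This does not depend on the choice of $R$, and $0$ is attained.

\begin{claim}
Only finitely many $n$ are attained at $i$.
\end{claim}
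\begin{proof}
Say $\psi_i$ uses the first $q$ terms of $Y$ and is $k$-inconsistent
along the diagonal. Let $X$ show that $n$ is attained, and let
$c^0,\ldots,c^{n-1}$ be the tuples provided for the first block. The
$j$th terms of the blocks of $R_i$ realize $\Gamma_i(Y;e^j)$, as does
any infinite subsequence of them. So if $y_h^j$ lists the $j$th terms
of blocks $hq,\ldots,hq+q-1$, then $\psi_i(y^j_h;c^j)$ holds.

For any $f:\omega\to n$, we have $(y_h^{f(h)})_h\equiv_A(y_h^0)_h$.
Thus there is a $k$-inconsistent row of $n$ instances of $\psi_i$ such
that each $y_h^0$ satisfies instance number $f(h)$. Taking $f(h)$ to
be the various base $n$ digits of $h$, we get patterns of width $n$
and every finite depth. By NTP$_2$, $n$ is bounded.
\end{proof}

For $i\notin J$, let $n_i$ be the largest number attained at $i$, with
witness $X_i$. Put $n_l=0$ for $l\in J$. By Ramsey's theorem we may
assume that the $R_l$, as sequences of blocks, are mutually
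indiscernible over $A$ and all the $X_i$, and that each $R_l$ consists
of two infinite halves $W_l<T_l$. Let $u_l$ be the first block of
$W_l$ and let $c'=(u_l^{n_l})_l$. Choose $a'$ with $a'c'\equiv_A ac$.
Let $A'$ consist of $A$, $c'_J$, all the $X_i$, and all the $T_l$.

The rows $W_i$ with $i\notin J$ are mutually $A'$-indiscernible. By
Fact~\ref{basics}(c) there are $i\notin J$ and $a''$ with
$a''u\equiv_{A'}a'u_i$ for every block $u$ of $W_i$. Let $R'$ have
rows $W_i$ and $T_l$ for $l\ne i$. Then $P_i((X_i,a'c'_J);u_i,R')$
holds: use the tuples given by $P_i(X_i;u_i,R)$, followed by $c'$.
Hence $P_i((X_i,a''c'_J);u,R')$ holds for every block $u$ of $W_i$.
So $n_i+1$ is attained at $i$, a contradiction.
\end{proof}

\begin{lemma}\label{good-rows}
Suppose $\bdn(a/A)\le m$ and $r\ge m+n$. Then there are a set $J$ of
$n$ indices and sequences $I'_j\equiv_A I_j$ for $j\in J$, such that
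every path through the $I'_j$ realizes $\tp(c_J/Aa)$.
\end{lemma}
\begin{proof}
Use induction on $n$, for all $A$ and $I$ at once. The case $n=0$ is
trivial. For each $J$ of size $n-1$ in turn, apply Lemma~\ref{store},
add the resulting sequence $F_J$ to the base, and replace the array
with the new one. This does not change $c$. Let $A'$ be the final
base. The inductive hypothesis over $A'$ gives a set $J$ of size $n-1$
and sequences $I'_j$. Let $i$ be the index belonging to $F_J$. For any
term $f$ of $F_J$ and any path $c'_J$ through the $I'_j$,
\[ fc'_J\equiv_{Aa}fc_J\equiv_{Aa}c_ic_J.\]
So we can take $J\cup\{i\}$ and $I'_i=F_J$.
\end{proof}

\begin{corollary}\label{fibers}
Let $Z$ be type-definable over $A$, with a mutually $A$-indiscernible
pattern $\phi_i(x,y;c_{i,t})$ of depth $r$ whose rows are
$k$-inconsistent. Let $(a,b)\in Z$ realize the first column, and let
$m=\bdn(a/A)\le r$. Then the fiber $Z_a$ has a pattern of depth $r-m$
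with $k$-inconsistent rows, built from the formulas $\phi_i(a,y;z)$.
\qed
\end{corollary}

In particular $\bdn(X\times Y)=\bdn X+\bdn Y$, and $\bdn\Kk^n=nd$. By
Fact~\ref{basics}(b), a hypersurface in $\Kk^n$ has smaller burden.
Also $K$ is perfect, since otherwise some map $(x,y)\mapsto x^p+ay^p$
would be injective.

\section{Wide Sets}\label{sec-wide}
Call a type-definable set $X\subseteq\Kk^n$ \emph{full} if $\bdn
X=nd$. In order to use compactness, we keep track of the formulas in
the pattern. A \emph{shape} consists of an integer $k$ and finitely
many formulas whose instances are permuted by the affine bijections of
$\Kk^n$. Fix a shape. Call $X$ \emph{wide} if it has a pattern of
depth $nd$ built from these formulas, with $k$-inconsistent rows. In
this section and in \S\ref{sec-local}, a \emph{$w$-pattern} is such a
pattern of width $w$. Any finitely many full sets are wide for a
suitable shape.

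\begin{lemma}\label{wide}~
\begin{description}
\item[(a)] Wideness is a type-definable condition on parameters. It is
  preserved by affine bijections and by small directed intersections.
\item[(b)] If $X$ and $Y$ are wide, then $\{\delta:X\cap(Y+\delta)
  \text{ is wide}\}$ is full.
\item[(c)] Given a small family of wide sets, some wide set has a
  translate inside each of them.
\end{description}
\end{lemma}
\begin{proof}
Part (a) is compactness. For (b), write points of $X\times Y$ as
$(x,x-\delta)$, and apply Corollary~\ref{fibers} to the product
pattern, of depth $2nd$. We get $\delta$ such that $X\cap(Y+\delta)$
has a pattern of our shape, of depth $2nd-\bdn(\delta/A)$. Both this
depth and $\bdn(\delta/A)$ are at most $nd$, so both equal $nd$. Part
(c) follows from (a) and (b) by induction and compactness.
\end{proof}

For wide $Y$, let
\[ N(Y)=\{u: Y\cap(Y-u)\text{ is wide}\}.\]
This is a full symmetric set containing $0$. It is monotone in $Y$ and
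is unchanged when $Y$ is translated. For a small set $E\subseteq\Kk^n$
write $X^E=\bigcap_{e\in E}(X-e)$.

\begin{definition}
For type-definable $P,X\subseteq\Kk^n$, write $P\prec X$ if $X^E$ is
wide for every infinite sequence $E$ in $P$ which is indiscernible
over a small set defining $P$ and $X$.
\end{definition}
The choice of the small set is immaterial, because an indiscernible
sequence has a conjugate which is indiscernible over any given larger
set. By Ramsey's theorem, if $P\prec X$ then every infinite sequence
in $P$ has two terms differing by an element of $X-X$.

\begin{lemma}\label{triangle}~
\begin{description}
\item[(a)] If $X$ is wide, then $N(Y)\prec X$ for some wide $Y$.
\item[(b)] If $N(Y)\prec X$ and $P\prec Y$, then $P-P\prec X$.
\end{description}
\end{lemma}
\begin{proof}
(a) Say $X$ is defined over $A$. Fix an $A$-definable $X'\supseteq X$
and integers $w,l$. Let $\theta(\bar x;u)$ say that $\bar x$ lists
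witnesses for a $w$-pattern and that $\bar x+u\subseteq X'$. We claim
that for some wide $Y$, there is no infinite sequence $(u_j)$ in
$N(Y)$ along which $\theta$ is $l$-inconsistent.

Otherwise, choose such sequences $(u_{i,j})_j$ recursively, keeping
all the sets
\[ Z_\eta=X\cap\bigcap_{i<r}(X-u_{i,\eta(i)})\qquad(\eta\in\omega^r)\]
wide. To do so, take row $r$ inside $N(Y)$, where $Y$ is a wide set
with a translate in every $Z_\eta$. Each $Z_\eta$ contains witnesses
for a $w$-pattern, so all paths through the array
$\theta(\bar x;u_{i,j})$ are consistent. This contradicts NTP$_2$.

By Lemma~\ref{wide}(c), one $Y$ serves for all $X',w,l$. Then every
$\theta$ is consistent along every $A$-indiscernible sequence $E$ in
$N(Y)$, and so $X^E$ is wide.

(b) Let $e_j=p_j-p'_j$ be an indiscernible sequence with $p_j,p'_j\in
P$. We may assume that the sequence of pairs $(p_j,p'_j)$ is
indiscernible. The sets $T=\bigcap_j(Y-p_j)$ and
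$T'=\bigcap_j(Y-p'_j)$ are wide, so $T\cap(T'+\delta)$ is wide for
some $\delta$. Translating by $p_j$ shows that $Y\cap(Y+e_j+\delta)$
is wide. Thus $e_j+\delta\in N(Y)$ for all $j$. By Ramsey's theorem we
can choose $\delta$ with this last property so that $(e_j)$ is
indiscernible over $\delta$ as well. Then $\bigcap_j(X-e_j-\delta)$ is
wide, and hence so is $\bigcap_j(X-e_j)$.
\end{proof}

\begin{lemma}\label{boxes}
For every wide $X\subseteq\Kk^n$ and every $m$, there are full
type-definable $P_1,\ldots,P_n\subseteq\Kk$ with
$\prod_i(P_i-P_i)^{(m)}\prec X$.
\end{lemma}
\begin{proof}
Choose wide sets $Y_0=X,Y_1,\ldots,Y_{r+1}$ with $N(Y_{j+1})\prec
Y_j$, where $2^r\ge4mn$. Let $V=N(Y_{r+1})$. Repeated use of
Lemma~\ref{triangle}(b) gives $V^{(2^r)}\prec X$.

Fix $\mu\ne0,1$, and let $g_i$ multiply the $i$th coordinate by $\mu$.
By Lemma~\ref{wide}(c) there is a wide $Y$ with $N(Y)\subseteq
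V\cap\bigcap_ig_i^{-1}V$. Let $P_i$ be $\mu-1$ times the $i$th
projection of $N(Y)$. These sets are full, since $N(Y)$ is full and
burden is additive on products. The copy of $P_i$ on the $i$th axis
consists of the vectors $g_iv-v$ with $v\in N(Y)$, so it lies in
$V^{(2)}$. The lemma follows.
\end{proof}

\section{The Canonical Topology}\label{sec-top}
Let $\Nn$ be the family of definable subsets of $\Kk$ containing $X-X$
for some full definable $X$. By Lemma~\ref{wide}(b) it is a filter. It
is closed under dilation, and its members are full. By saturation, any
small intersection of its members has a non-zero element.

\begin{lemma}\label{sums}
For every $U\in\Nn$ and every $m$, there is a symmetric $V\in\Nn$ with
$V^{(m)}\lesssim U$.
\end{lemma}
\begin{proof}
Say $X-X\subseteq U$, and take a full $P$ with $(P-P)^{(m)}\prec X$.
No infinite sequence in $(P-P)^{(m)}$ has all its differences outside
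$X-X$. By compactness this remains true when $P$ is replaced by a
suitable definable superset $P'$. Let $V=P'-P'$. A maximal sequence of
this kind in $V^{(m)}$ is finite, and gives the covering.
\end{proof}

\begin{lemma}\label{guard}
There are $U_0\in\Nn$ and a countable $S\subseteq\Kk$ with the
following property. For every $U\in\Nn$ there are $V\in\Nn$ and
$C<\omega$ such that for all $c\in\Kk$,
\[ cS\lesssim V\implies cU_0\lesssim_C U.\]
\end{lemma}
\begin{proof}
Call a pattern in $\Kk$, with chosen witnesses $x_\eta$,
\emph{$m$-robust} if for some symmetric $U'\in\Nn$, every point of
$x_\eta+U'^{(m)}$ is a witness for the path $\eta$, for all $\eta$.
Let $r_m\le d$ be the greatest depth of an $m$-robust pattern,
allowing depth $0$. The sequence $r_m$ is non-increasing, so
$r_m=r_{m+1}=r$ for some $m$. Fix an $(m+1)$-robust pattern of depth
$r$. Let $U_0$ be its set $U'$, and let $S$ be its set of witnesses.

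Given $U$, choose a symmetric $V\in\Nn$ with $V^{(2m+2)}\lesssim U$.
Suppose no $C$ works. Then for each $w$ there are $c\ne0$ with
$cS\lesssim V$, and $b_1,\ldots,b_w\in U_0$ with $c(b_t-b_{t'})\notin
V^{(2m+2)}$ for $t\ne t'$. By the product Ramsey theorem, our pattern
has a subpattern of width $w$ for which all the $cx_\eta$ lie in a
single translate $z+V$. Add the $2$-inconsistent row
\[ cx\in z+cb_t+V^{(m+1)}\qquad(1\le t\le w).\]
With the witnesses $x_\eta+b_t$ and the set $U_0\cap c^{-1}V$, the
enlarged pattern is $m$-robust. By compactness there is such a pattern
of infinite width, for some $c\ne0$. Its depth is $r+1$, a
contradiction.
\end{proof}

\begin{theorem}\label{topology}
There is a $K$-definable set $B\subseteq\Kk$ such that
\begin{description}
\item[(a)] the dilates of $B$ form a neighborhood basis at $0$ for a
  ring topology $\tau$, in which $B$ is bounded;
\item[(b)] $B$ is full;
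\item[(c)] for every $U\in\Nn$ there is $\lambda\ne0$ with $\lambda
  B\lesssim U$.
\end{description}
Either $\tau$ is Hausdorff, or $B=\Kk$ and $\tau$ is indiscrete.
\end{theorem}
\begin{proof}
Choose $m_0\ne0$ with $m_0S\subseteq U_0$. Let $M$ be a small
$\aleph_1$-saturated model containing $m_0$, $S$, and the parameters
of $U_0$. If $U$ is $M$-definable, the sets $V$ in Lemmas~\ref{sums}
and \ref{guard} can be taken $M$-definable, by Lemma~\ref{wide}(a).
Let $C$ be the constant of Lemma~\ref{guard} for $U=U_0$, and put
\[ J=\{c: cU_0\lesssim U\text{ for every $M$-definable }U\in\Nn\},
 \qquad B=\{c: cU_0\lesssim_C U_0\}.\]
By Lemma~\ref{sums}, $J$ is an $M$-linear subspace of $\Kk$. Clearly
$BJ\subseteq J$. By Lemma~\ref{guard}, $J$ contains the intersection
of the $M$-definable members of $\Nn$. Also $J\subseteq B$: if $c\in
J$, then $cS\subseteq cm_0^{-1}U_0\lesssim V$ for every $M$-definable
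$V\in\Nn$, and Lemma~\ref{guard} applies. So $J\ne0$, and (b) follows
by compactness.

For $m_1,m_2\in M^\times$, any non-zero $c\in J$ satisfies
\[ c(B-B)\subseteq B,\qquad cB\cdot B\subseteq B,\qquad
   cB\subseteq m_1B\cap m_2B.\]
So the sentence asserting that for all $m_1,m_2\ne0$ there is such a
$c\ne0$ holds in $M$, and hence in $\Kk$. This gives (a). If
$B\ne\Kk$, its dilates intersect in $\{0\}$.

For (c), fix distinct $u_0,\ldots,u_C\in U_0$. By the pigeonhole
principle,
\[ B\subseteq\bigcup_{j\ne l}(u_j-u_l)^{-1}(U_0-U_0).\]
Given $U$, take $U'\in\Nn$ with $U'-U'\lesssim U$, and take $V$ as in
Lemma~\ref{guard} for $U'$. Any $\lambda\ne0$ with
$\lambda(u_j-u_l)^{-1}S\subseteq V$ for all $j\ne l$ has $\lambda
B\lesssim U$.

Finally we descend to $K$. If $B'$ also satisfies (a)--(c), then
$\lambda B\lesssim B'-B'$ for some $\lambda\ne0$, so $B$ lies in a
dilate of $B'$. Thus a definable set satisfies (a)--(c) exactly when
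it lies between two dilates of $B$. The set of parameters for which
the formula defining $B$ gives such a set is therefore definable and
automorphism invariant. So it has a point in $K$.
\end{proof}

From now on, topological terms refer to $\tau$ unless another topology
is named. A \emph{ball} around $x\in\Kk^n$ is a set $x+\lambda B^n$
with $\lambda\ne0$. By saturation, a small intersection of balls
around $x$ contains a ball around $x$.

\begin{corollary}\label{thick}
If $X\subseteq\Kk^n$ is wide, then $\lambda B^n\prec X$ for some
$\lambda\ne0$.
\end{corollary}
\begin{proof}
Take $P_i$ as in Lemma~\ref{boxes} with $m=2$, defined over $A$.
Choose $\lambda$ so that $\lambda B\lesssim P'-P'$ for all $i$ and all
$A$-definable $P'\supseteq P_i$. Let $(a_j)$ be a sequence in $\lambda
B^n$ which is indiscernible over all the parameters involved,
including those of the coverings. By compactness, the indiscernible
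sequence $(a_j-a_0)_{j\ge1}$ lies in $\prod_i(P_i-P_i)^{(2)}$. So
$\bigcap_{j\ge1}(X-a_j)$ is wide, and by indiscernibility so is
$\bigcap_{j\ge0}(X-a_j)$.
\end{proof}

\section{The Places}\label{sec-places}
For a small model $M\supseteq K$, let
\[ \Oo_M=\bigcup_{m\in M^\times}mB,\qquad
   \fa_M=\bigcap_{m\in M^\times}mB.\]
Then $\Oo_M$ is a ring containing $M$, and $\fa_M$ is a non-zero ideal
in it. We drop the subscript when $M=K$. Until the end of
Theorem~\ref{hull}, assume that $\tau$ is Hausdorff, so that $\fa$ is
a proper ideal.

\begin{lemma}\label{breadth}
For any $x_0,\ldots,x_d\in\Kk$, some $x_i$ lies in $\sum_{j\ne i}\Oo
x_j$.
\end{lemma}
\begin{proof}
Otherwise, take distinct $m_0,m_1,\ldots\in B(K)$. The formulas $x\in
m_tx_i+\sum_{j\ne i}x_jB$ form a pattern of depth $d+1$, with
$2$-inconsistent rows and witnesses $\sum_im_{\eta(i)}x_i$.
\end{proof}

Recall that if $O_1,\ldots,O_s$ are pairwise incomparable valuation
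rings with maximal ideals $\fm_i$, and $R=\bigcap_iO_i$, then $R$ maps
onto $\prod_iO_i/\fm_i$, its maximal ideals are the $\fm_i\cap R$, and
its localizations at these ideals are the $O_i$ \cite[\S3.2]{EP}.
Suppose the $O_i$ contain $\Oo$. Applying Lemma~\ref{breadth} to lifts
of the primitive idempotents of $\prod_iO_i/\fm_i$ shows that $s\le
d$. So there are at most $d$ minimal valuation rings of $\Kk$
containing $\Oo$. Call them $O_1,\ldots,O_s$, with residue fields
$k_i$. Their intersection $R$ is the integral closure of $\Oo$. They
are non-trivial, because $\Oo$ is not a field.

\begin{lemma}
There are $K$-definable sets $D_i$ with $\fm_i\subseteq D_i\subseteq
O_i$. Moreover $O_i=K\cdot D_i$.
\end{lemma}
\begin{proof}
The ring $R$ is $\vee$-definable over $K$. Choose $b_i\in R$ lying in
$\fm_i$ and in no other $\fm_j$. Then $x\in O_i$ if and only if there
is $y\in R$ with $xy\in R$ and $yR+b_iR=R$. So $O_i$ is
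$\vee$-definable over $Kb_i$. It has finitely many conjugates over
$K$. An invariant equivalence relation with finitely many classes is
trivial on a complete type over a model, so $O_i$ is $K$-invariant.
Hence $O_i$ is $\vee$-definable over $K$, the ideal $\fm_i$ is
type-definable over $K$, and compactness gives $D_i$. If $D'\subseteq
O_i$ is $K$-definable, then $cD'\subseteq D_i$ for all $c\in\fm_i$,
hence for some $c\in K^\times$.
\end{proof}

The dilates of $D_i$ are a basis for the valuation topology of $O_i$.
So they also define a place $\tau_i$ of $K$. These places are
distinct, as $O_i=K\cdot D_i$, and they are coarser than $\tau$. The
ideal $\fm_i$ consists of the $\tau_i$-infinitesimals over $K$. By
(V2), applied to the minimal polynomial of a primitive element,
\begin{equation}\label{embed}
\text{a finite extension of $K$ embeds in $k_i$ if and only if it
embeds in $K_{\tau_i}$.}
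\end{equation}

Let $\tilde\tau$ be the join of the $\tau_i$. It has a basis
consisting of the dilates of $D=\bigcap_iD_i$. Put $R_M=M\cdot D$ and
$\fn_M=\bigcap_{m\in M^\times}mD$. Then $R_M$ contains $\Oo_M$ and is
integral over it, and $\fa_M\subseteq\fn_M$. The ring $R_M$ is the
intersection of the valuation rings $M\cdot D_i$, and $\fn_M$ is its
Jacobson radical. So $R_M/\fn_M$ is a finite product of fields, and
$1+\fa_M$ is a subgroup of $\Oo_M^\times$.

\begin{lemma}\label{dense}
$B$ is somewhere dense for $\tilde\tau$, and hence for each $\tau_i$.
\end{lemma}
\begin{proof}
Let $r(M)$ be the greatest $r$ for which there are
$x_1,\ldots,x_r\in\Oo_M$ with
\begin{equation}\label{irred}
 x_j\notin\fn_M+\sum_{l\ne j}\Oo x_l\quad\text{for all }j.
\end{equation}
It is non-decreasing in $M$, and at most $d$ by Lemma~\ref{breadth}.
Choose $M_0$ maximizing it.

Suppose $B$ is nowhere dense for $\tilde\tau$. We build small models
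$M_0\preceq M_1\preceq\cdots$ and non-empty definable
$\tilde\tau$-open sets $D\supseteq\Omega_0\supseteq\Omega_1
\supseteq\cdots$. Given $M_j$ and $\Omega_j$, take $\lambda_j$ with
$\Oo_{M_j}\subseteq\lambda_jB$. Take $\Omega_{j+1}$ and $\mu_j\ne0$
such that $\Omega_{j+1}$ misses $\lambda_jB+\mu_jD$, and put $\mu_j$
in $M_{j+1}$. Let $M=\bigcup_jM_j$. A point of $\bigcap_j\Omega_j$
lies in $R_M$ but not in $\Oo_M+\fn_M$.

So the image $\bar\Oo$ of $\Oo_M$ in $R_M/\fn_M$ is a proper subring.
Since $R_M/\fn_M$ is integral over it, $\bar\Oo$ is itself a finite
product of fields. It therefore has a non-zero complement in
$R_M/\fn_M$, as an $\bar\Oo$-module. Let $y\in R_M$ lift a non-zero
element of the complement. Appending $y$ to a longest tuple from
$\Oo_M$ satisfying (\ref{irred}) preserves (\ref{irred}). Hence
$r(M')>r(M)$ for any $M'\supseteq M$ containing $y$, a contradiction.
The assertion about $\tau_i$ follows from (V1).
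\end{proof}

\begin{theorem}\label{hull}
The map $\Oo/\fa\to\prod_ik_i$ is surjective, and its kernel is a nil
ideal. Consequently, a smooth affine $K$-scheme of finite type which
has a point over every $K_{\tau_i}$ has a point over $\Oo/\fa$.
\end{theorem}
\begin{proof}
By Lemma~\ref{dense}, $B-B$ is $\tilde\tau$-dense near $0$. So the
$\tilde\tau$-closure of $mB$ contains $D$ for some $m\in K^\times$. As
$\fn$ is a $\tilde\tau$-neighborhood of $0$ in $\Kk$, we get
$R=\Oo+\fn$. This is surjectivity.

Let $x\in\Oo\cap\fn$. The conditions $c\in\fa\setminus\{0\}$ and
$x/c\in D$ are finitely satisfiable in $K$, so some $c$ satisfies
them. Then $x/c$ is integral over $\Oo$. Clearing denominators gives
$x^r=\sum_{j<r}b_jc^{r-j}x^j$ with $b_j\in\Oo$, and so $x^r\in\fa$.
The last assertion follows from (\ref{embed}) and the lifting property
of smooth schemes.
\end{proof}

If $\tau$ is indiscrete, set $s=0$.

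\begin{proof}[Proof (of Theorem~\ref{main}(\ref{m1}))]
We show that $\Sigma\subseteq\{\tau_1,\ldots,\tau_s\}$. Let
$\sigma\in\Sigma$. Some finite Galois extension of $K$ does not embed
in $K_\sigma$. So by (V2) there is a non-constant $g\in K[t]$ such
that $1/g(K)$ is $\sigma$-bounded. The set $X=1/g(\Kk)$ is full, so a
dilate of $B$ is covered by finitely many translates of $X-X$. This
also holds in $K$. Hence $B(K)$ is $\sigma$-bounded, and in particular
$\tau$ is Hausdorff. By compactness, the elements of $D(K)$ satisfy
monic equations of bounded degree with coefficients in a fixed dilate
of $B(K)$. So $D(K)$ is $\sigma$-bounded. By (V1), $\sigma$ is one of
the $\tau_i$.
\end{proof}

\section{Local Finiteness}\label{sec-local}
Here $\tau$ may be Hausdorff or indiscrete. Fix $n$ and a shape for
which the balls in $\Kk^n$ are wide. For type-definable $X$, let
\[ X^\sharp=\{x:\text{every ball around $x$ meets $X$ in a wide set}\}.\]
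Suppose $X$ is defined over $A\supseteq K$. For an $A$-definable
$X'\supseteq X$, let $C(X',w)$ be the set of $x$ such that every ball
around $x$ meets $X'$ in a set with a $w$-pattern. These sets are
closed and $A$-definable, and their intersection is $X^\sharp$.

\begin{lemma}\label{sharp}
If $X$ is wide, then so is $X^\sharp$.
\end{lemma}
\begin{proof}
Let $p\subseteq X$ be a wide complete type over $A$. If
$p\not\subseteq X^\sharp$, then $p$ is disjoint from some $C(X',w)$.
The witnesses of a pattern in $p$ form a small set. So for some
$\lambda\ne0$ they all lie in
\[ X_\lambda=\{x\in X: X'\cap(x+\lambda B^n)\text{ has no $w$-pattern}\},\]
which is therefore wide. Take $\mu\ne0$ with $\mu B-\mu
B\subseteq\lambda B$. Some translate of $\mu B^n$ meets $X_\lambda$ in
a wide set, and any point of that set violates the definition of
$X_\lambda$.
\end{proof}

\begin{lemma}\label{nowhere}
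A closed, nowhere dense, definable set is not wide.
\end{lemma}
\begin{proof}
Suppose $Z$ is a counterexample, and let $r=nd+1$. We choose vectors
$u_0,u_1,\ldots$ and balls $B_0\supseteq B_1\supseteq\cdots$ around
$0$. Along the way we shrink $r$ wide sets $Y_0,\ldots,Y_{r-1}$, all
initially equal to $Z$.

At stage $m$, let $i\equiv m\pmod r$. Let $E$ be the set of sums of
subfamilies of $u_0,\ldots,u_{m-1}$. The set $Z'=Z-E$ is closed and
nowhere dense. Pick $z\in Y_i^\sharp$. There is
\[ u_m\in B_m\cap\bigcap_lN(Y_l)\quad\text{with}\quad z+u_m\notin Z'.\]
Indeed, by Corollary~\ref{thick} there is a ball $B'$ with
$B'-B'\subseteq B_m$ and $B'\prec Y_l$ for all $l$. By nowhere
density, $B'$ contains a sequence with $z+a_j-a_{j'}\notin Z'$ for
$j'<j$. Make it indiscernible and take $u_m=a_1-a_0$.

Now choose $B_{m+1}$ so that $z+u_m+B_{m+1}-B_{m+1}$ misses $Z'$.
Replace $Y_i$ with $Y_i\cap(z+B_{m+1})$. For $l\ne i$, replace $Y_l$
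with $Y_l\cap(Y_l-u_m)$.

At the end, let $y_i$ lie in every version of $Y_i$. For each $i$,
consider the pairwise inconsistent formulas
\[ x+y_i\in(Z+B_m)\setminus(Z+B_{m+1})\qquad(m\equiv i\bmod r).\]
Given stages $m_i\equiv i$, we check that $x=\sum_iu_{m_i}$ satisfies
the corresponding path. Undoing the stages in reverse order shows that
$y_i+\sum_{l\ne i}u_{m_l}\in Z$. So $x+y_i\in Z+B_{m_i}$. In the same
way, $y_i+\sum_{m_l>m_i}u_{m_l}\in z+B_{m_i+1}$, where $z$ is the
point from stage $m_i$. By the choice of $B_{m_i+1}$, this gives
$x+y_i\notin Z+B_{m_i+1}$. We have found a pattern of depth $nd+1$ in
$\Kk^n$, which is impossible.
\end{proof}

\begin{corollary}\label{interior}
If $X$ is wide, then $X^\sharp$ has non-empty interior.
\end{corollary}
\begin{proof}
Let $x$ realize a wide complete type over $A$ inside $X^\sharp$. By
Lemma~\ref{nowhere}, $x$ is not on the boundary of any $C(X',w)$. So
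each of these sets contains a ball around $x$, and so does their
intersection.
\end{proof}

\begin{theorem}\label{finite}
Let $(S_b)$ be a definable family of subsets of $\Kk^n$, any two of
which are equal or disjoint. Let $\Omega$ be a non-empty open set.
Then only finitely many of the sets $S_b$ satisfy $\Omega\subseteq
S_b^\sharp$.
\end{theorem}
\begin{proof}
Suppose that infinitely many do. We may assume $\Omega$ is definable.
For a small model $M$, call a small non-empty $E\subseteq\Kk^n$
\emph{$M$-negligible} if $X^E$ is wide for every wide $M$-definable
$X$.

\begin{claim}\label{common}
There is $M$ such that for every $M$-negligible $E$, some point lies
in $(S_b^E)^\sharp$ for infinitely many distinct sets $S_b$.
\end{claim}
\begin{proof}
Suppose not. Fix distinct sets $S_{b_0},S_{b_1},\ldots$ with
$\Omega\subseteq S_{b_t}^\sharp$. We build patterns of every finite
depth, in which each path $\eta$ holds on a non-empty definable open
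set $\Omega_\eta\subseteq\Omega$. This will contradict finite burden.

Given such a pattern, let $M$ contain the $b_t$ and define the
$\Omega_\eta$. Let $E$ be a counterexample for $M$. After translating,
$0\in E$. By compactness, the type-definable relation
$x\in(S_b^E)^\sharp$ implies a formula $\chi(x;b)$ such that the row
$\chi(x;b_t)$ is $l$-inconsistent for some $l$. Add this row. The set
$(S_{b_t}\cap\Omega_\eta)^E$ is wide and lies in
$S_{b_t}^E\cap\Omega_\eta$. By Corollary~\ref{interior},
$(S_{b_t}^E)^\sharp$ contains a non-empty open subset of the closure
of $\Omega_\eta$, and hence one of $\Omega_\eta$. So each new path
holds on an open set, as required.
\end{proof}

Fix this $M$. We now construct rows $(\delta_{i,t},b_{i,t})_{t<\omega}$
for $i=0,1,\ldots$, with the sets $S_{b_{i,t}}$ distinct within each
row. Write $x_\eta=\sum_{i<r}\delta_{i,\eta(i)}$ for
$\eta\in\omega^r$. After $r$ rows, we require that
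\begin{itemize}
\item the set $E=\{x_\eta:\eta\in\omega^r\}$ is $M$-negligible;
\item for each $i<r$, the set
  $Y_i=\bigcap_\eta(S_{b_{i,\eta(i)}}-x_\eta)$ is wide.
\end{itemize}
To add a row, use Corollary~\ref{thick} to find a ball $B'$ around $0$
with $B'\prec Y_i$ for $i<r$, and $B'\prec X^E$ for every wide
$M$-definable $X$. By Claim~\ref{common} there are distinct sets
$S_{b_t}$ and a point $x$ lying in every $(S_{b_t}^E)^\sharp$. Apply
Lemma~\ref{wide}(c) to the intersections of the $S_{b_t}^E$ with a
sufficiently small ball around $x$. We obtain $\delta_t\in B'$ such
that
\[ Y_r=\bigcap_t(S_{b_t}^E-\delta_t)\]
is wide. These conditions are type-definable, so we may take
$(\delta_t,b_t)_t$ indiscernible over everything chosen earlier. This
is the new row. It replaces each $X^E$, and each $Y_i$ with $i<r$, by
the intersection of its translates by the $-\delta_t$. By the choice
of $B'$, these sets stay wide.

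After $r$ rows, pick $y_i\in Y_i$. The formulas $x+y_i\in S_{b_{i,t}}$
form a pattern of depth $r$ with witnesses $x_\eta$. For $r>nd$ this
is a contradiction.
\end{proof}

\section{Finite Extensions}\label{sec-ext}
Identify monic polynomials of degree $n$ with points of $\Kk^n$. For
separable $f$, let
\[ S_f=\{g:\Kk[t]/(g)\cong\Kk[t]/(f)\}.\]
This is a definable family whose members are equal or disjoint. Let
$\chi_f(\alpha)$ be the characteristic polynomial of
$\alpha\in\Kk[t]/(f)\cong\Kk^n$. It is a polynomial function of $f$
and $\alpha$. The generators of the algebra are the $\alpha$ with
$\chi_f(\alpha)$ separable, and they form the complement of a
hypersurface. The map $\chi_f$ sends them onto $S_f$, with fibers of
size at most $n!$.

Start with a shape for which balls are wide. Since hypersurfaces are
not full, the generators in any ball form a wide set. Enlarge the
shape by the push-forwards of its formulas along the maps $\chi_f$, as
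in Fact~\ref{basics}(b). By continuity of $\chi_f$, we then have
$S_f\subseteq S_f^\sharp$ for every $f$. Thus $S_f^\sharp$ is the
closure of $S_f$, and by Corollary~\ref{interior} it has non-empty
interior.

\begin{proof}[Proof (of Theorem~\ref{main}(\ref{m3}))]
Since $K$ is infinite, we can write $L=K[t]/(f)$. Let $L'=K[t]/(f')$
have the same dimension as $L$ and the same localizations at $\Sigma$.
We claim that $S_f$ lies in the closure of $S_{f'}$. This is trivial
if $\tau$ is indiscrete, so assume it is Hausdorff.

The claim is first order, so it is enough to treat $g\in S_f(K)$. The
scheme of isomorphisms from $K[t]/(g)$ to $L'$ is finite \'etale. It
has a point over each $K_{\tau_i}$, since $K_{\tau_i}$ is
algebraically closed when $\tau_i\notin\Sigma$. By Theorem~\ref{hull}
it has a point over $\Oo/\fa$. Lifting the image of $t$, we get
$\alpha\in\Oo^n$ with $\chi_{f'}(\alpha)\equiv g\pmod{\fa}$. The
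discriminant of $\chi_{f'}(\alpha)$ is congruent to that of $g$, so it
is non-zero. Hence $S_{f'}$ meets every $K$-definable ball around $g$,
proving the claim.

It follows that $S_{f'}^\sharp$ contains the interior of $S_f^\sharp$.
By Theorem~\ref{finite} there are finitely many possibilities for
$S_{f'}$, and hence for $L'$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{main}(\ref{m2}))]
The statement is trivial for $\sigma\notin\Sigma$, so let
$\sigma=\tau_i$. The closure of $S_f$ contains a ball. By
Lemma~\ref{dense}, $S_f$ is $\sigma$-dense in a non-empty
$\sigma$-open set $\Omega$, which we may take to be $K$-definable.
Choose $\alpha\in K^n$ with $\chi_f(\alpha)\in S_f\cap\Omega$. If $g$
is $\sigma$-close to $f$, then $\chi_g(\alpha)$ is separable, lies in
$\Omega$, and defines the same algebra as $g$. So it suffices to treat
separable $g\in\Omega(K)$.

By saturation there is $\beta\in\Kk^n$ with $\chi_f(\beta)\equiv
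g\pmod{\fm_i}$. Then $\beta$ is integral over $O_i$. As the
discriminant of $f$ is a unit, $\beta\in O_i^n$. Its residue gives an
isomorphism $k_i[t]/(g)\cong k_i[t]/(f)$. This isomorphism is defined
over a finite extension of $K$, so (\ref{embed}) finishes the proof.
\end{proof}

\begin{corollary}\label{powers}
Let $p$ be a prime different from the characteristic. Then
$K_\sigma^{\times p}$ is open in $K_\sigma$ for every place $\sigma$.
For any finite set of places, $K^\times$ maps onto $\prod_\sigma
K_\sigma^\times/K_\sigma^{\times p}$.
\end{corollary}
\begin{proof}
Taking $f=t^p-1$, we see that $K_\sigma^{\times p}$ contains all
elements of $K$ near $1$. It is closed in $K_\sigma^\times$, by (V2)
applied to $K_\sigma$. As $K$ is dense in $K_\sigma$, it is open. The
second assertion follows from (V1).
\end{proof}

\section{The Hasse Principle}\label{sec-hasse}
We use the Koopman--von Neumann theorem in the following form. Let
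$\pi$ be a unitary representation of a discrete abelian group, and let
$v$ be orthogonal to every eigenvector. Then for every vector $w$, the
function $u\mapsto|\langle\pi(u)v,w\rangle|$ has average $0$ under
every invariant mean.

\begin{lemma}\label{open}
Let $H\le\Kk^\times$ be a $K$-definable subgroup. Suppose that
$X-Y\subseteq H\cup\{0\}$ for some full definable $X,Y\subseteq\Kk$.
Then $1+\fa\subseteq H\cup\{0\}$.
\end{lemma}
\begin{proof}
Choose $\delta\ne0$ such that $Z=X\cap(Y+\delta)$ is full. Then
$\delta+(Z-Z)\subseteq X-Y$. So $\delta\in H$, and $1+U\subseteq
H\cup\{0\}$ for $U=\delta^{-1}(Z-Z)$. By Corollary~\ref{thick} there
is a small model $M\supseteq K$ such that
\begin{equation}\label{delta}
\text{every infinite sequence in $\fa_M$ has two terms differing by an
element of $U$.}
\end{equation}
Let $G$ be the multiplicative group $(1+\fa_M)\setminus\{0\}$. It is
enough to show $G\subseteq H$. Indeed, then $1+mB\subseteq H\cup\{0\}$
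for some $m\in M^\times$, and hence for some $m\in K^\times$.

Suppose $T=G\setminus H$ is non-empty. The maps $x\mapsto\lambda x+u$,
with $\lambda\in G$ and $u\in\fa_M$, form a solvable group acting on
$1+\fa_M$. Let $\mu$ be an invariant finitely additive probability
measure on all subsets of $1+\fa_M$, and let $L^2(\mu)$ be the
associated Hilbert space. Then $\mu(T)\ge1/2$. The vector $1_T$ is
fixed by a subgroup $G_0$ of finite index in $G$: either $G\cap H$ has
finite index, or it is null and $1_T=1$. Let $\pi$ be the
representation of $\fa_M$ by translations.

\begin{claim}
$1_T$ is orthogonal to the $\xi$-eigenspace of $\pi$, for every
non-trivial character $\xi$ of $\fa_M$.
\end{claim}
\begin{proof}
Suppose the projection of $1_T$ to the $\xi$-eigenspace is non-zero.
For $\lambda\in G_0$, the projection to the eigenspace of
$u\mapsto\xi(\lambda u)$ has the same norm. By Bessel's inequality,
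$\xi$ is fixed by a subgroup $G_1$ of finite index in $G$. The
$\Oo_M$-module
\[ \fb=\{y\in\fa_M:\xi(y\fa_M)=1\}\]
contains $G_1-1$, so it has finite index in $\fa_M$. The quotient is a
vector space over the infinite field $M$, so $\fb=\fa_M$. Every
$u\in\fa_M$ is a product of two elements of $\fa_M$, because the
conditions $y\in\fa_M\setminus\{0\}$ and $u/y\in\fa_M$ are finitely
satisfiable in $M$. Hence $\xi$ is trivial.
\end{proof}

Let $P$ be the projection to the $\pi$-invariant vectors. It preserves
non-negativity. If $T'\subseteq T$ has positive measure, then
\[ \langle1_{T'},P1_T\rangle\ \ge\ \langle1_{T'},P1_{T'}\rangle
   \ \ge\ \mu(T')^2.\]
By the Claim, the Koopman--von Neumann theorem applies to $1_T-P1_T$.
So $\mu(T'\cap(T+u))>0$ for almost all $u\in\fa_M$, with respect to
the translate of $\mu$ on $\fa_M$. In particular this holds for some
$u$ with $1+u\in T'$.

Start with $u_0=0$, and apply this repeatedly to
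$T'=\bigcap_{i<j}(T+u_i)$ to choose $u_j$. We obtain a sequence in
$\fa_M$ with $1+u_j-u_i\in T$ for all $i<j$. Then no $u_j-u_i$ lies in
$U$, contradicting (\ref{delta}).
\end{proof}

Every finite extension of $K$ has finite burden, so everything proved
so far applies to it as well.

\begin{lemma}\label{brauer}
The map $\Br(K)\to\bigoplus_{\sigma\in\Sigma}\Br(K_\sigma)$ is
injective.
\end{lemma}
\begin{proof}
Suppose $\alpha$ lies in the kernel and has prime order $p$. As $K$ is
perfect, $p$ is not the characteristic. Take a finite Galois splitting
field containing the $p$th roots of unity. Over the fixed field of a
Sylow $p$-subgroup, $\alpha$ is still non-zero, and the splitting
field is reached by a tower of cyclic extensions of degree $p$.
Replace $K$ with the last field in this tower over which
$\alpha\ne0$. Then $\alpha$ is still trivial at every place. It is now
a cyclic algebra $(a,b)$ split by $E=K(a^{1/p})$. So $b$ is a norm
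from $E$ at every place, but is not a norm globally.

Let $H\le\Kk^\times$ be the group of norms from $E\otimes\Kk$. Since
$x^p-ay^p$ is the norm of $x-a^{1/p}y$, Lemma~\ref{open} gives
$1+\fa\subseteq H\cup\{0\}$. If $\tau$ is indiscrete, then
$H=\Kk^\times$. Otherwise, apply Theorem~\ref{hull} to the smooth
variety $N_{E/K}(z)=b$. It shows that $H$ meets $b+\fa=b(1+\fa)$.
Either way $b\in H$. So $b$ is a norm in $K$, a contradiction.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{main}(\ref{m4}))]
We use standard facts from \cite{Serre}. If $\Sigma$ is empty, then
every finite extension of $K$ has trivial Brauer group, so $K$ has
cohomological dimension at most $1$. Assume $\Sigma\ne\emptyset$. We
may take $A$ to be $p$-primary. If $p$ is the characteristic then both
sides vanish, so assume it is not.

Let $\Xi$ be the disjoint union of the profinite spaces
$\Gal(K)/\Gal(K_\sigma)$ for $\sigma\in\Sigma$. Let $Q(A)$ be the
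module of locally constant functions $\Xi\to A$, modulo constants.
The functor $Q$ is exact. By Shapiro's lemma and (V3), each finite
$L/K$ gives a long exact sequence
\[ \cdots\to H^q(L,A)\to\bigoplus_\rho H^q(L_\rho,A)\to
   H^q(L,Q(A))\to H^{q+1}(L,A)\to\cdots,\]
where $\rho$ runs over the places of $L$ above $\Sigma$. These include
all of $\Sigma(L)$. It suffices to show that $H^q(K,Q(A))=0$ for
$q\ge1$.

If $L$ contains the $p$th roots of unity, then Corollary~\ref{powers}
and Lemma~\ref{brauer}, applied to $L$, give $H^1(L,Q(\Zz/p))=0$.
Passing to the limit, $H^1(\Pi,Q(\Zz/p))=0$ for a Sylow $p$-subgroup
$\Pi$ of $\Gal(K)$. Finite $p$-primary $\Pi$-modules are filtered by
copies of $\Zz/p$, so $H^1(\Pi,Q(A))=0$ for all $p$-primary $A$.
Restriction to $\Pi$ is injective, so $H^1(K,Q(A))=0$.

Finally, embed $A$ in the module $A'$ of locally constant functions
$\Gal(K)\to A$. This module is acyclic for every closed subgroup, so
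the long exact sequence shows that $Q(A')$ is acyclic. Hence
$H^{q+1}(K,Q(A))\cong H^q(K,Q(A'/A))$ for $q\ge1$, and we finish by
induction.
\end{proof}

\begin{corollary}\label{consequences}
Let $K$ be an infinite field of finite burden, and let
$\Sigma=\Sigma(K)$.
\begin{description}
\item[(a)] $\Br(K)\cong\bigoplus_{\sigma\in\Sigma}\Br(K_\sigma)$.
\item[(b)] $H^1(K,T)\cong\bigoplus_{\sigma\in\Sigma}H^1(K_\sigma,T)$
  for every torus $T$ over $K$. In particular, for any finite $L/K$,
  an element of $K^\times$ is a norm from $L$ if and only if it is a
  norm from $L\otimes K_\sigma$ for all $\sigma\in\Sigma$.
\item[(c)] In characteristic $\ne2$, a non-degenerate quadratic form
  in at least three variables is isotropic over $K$ if and only if it
  is isotropic over $K_\sigma$ for all $\sigma\in\Sigma$.
\item[(d)] If $K_\sigma$ is bounded for all $\sigma\in\Sigma$, then
  $K$ is bounded. If $K$ has no definable place, then $\Gal(K)$ is
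  small and projective.
\end{description}
\end{corollary}
\begin{proof}
Part (a) is Theorem~\ref{main}(\ref{m4}) for the module of roots of
unity.

For (b), choose an exact sequence of tori $1\to T''\to T'\to T\to1$
with $T'$ quasi-trivial. Then $H^1(-,T)$ is the kernel of
$H^2(-,T'')\to H^2(-,T')$. Over a perfect field, $H^2$ of a torus is
$H^2$ of its torsion subgroup, so Theorem~\ref{main}(\ref{m4})
applies. The statement about norms is the case of the norm one torus.

For (c), write the form as $a_1x_1^2+a_2x_2^2+h(x_3,\ldots)$. At each
$\sigma\in\Sigma$ the zeros are Zariski dense in the quadric, so there
is a zero with $h\ne0$. By (V1) and Corollary~\ref{powers}, $h$
represents some $c\in K^\times$ lying in the square classes of all
these local values. The form $\langle a_1,a_2,c\rangle$ is then
isotropic at each $\sigma\in\Sigma$. By (a) it is isotropic over $K$,
and hence so is the original form.

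Part (d) follows from parts (\ref{m1}), (\ref{m3}), and (\ref{m4}) of
Theorem~\ref{main}.
\end{proof}

\end{document}
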